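\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Ex}[Th]{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ovd}{\overline{d}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Spin $O(N)$ model on locally tree-like graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 82B20. Secondary: 05C80, 60K35}
\keywords{XY model, Heisenberg model, Bethe approximation, random graphs}

\begin{abstract}
The spin $O(N)$ model on a graph $G=(V,E)$ assigns a unit vector $\sigma_v\in\mathbb{R}^N$ to each vertex. Its partition function is
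$$Z_G(\beta,h)=\int\exp\Big(\beta\sum_{uv\in E}\sigma_u\cdot\sigma_v+h\sum_{v\in V}\sigma_v^1\Big)\prod_{v\in V}d\sigma_v.$$
We prove that if $(G_n)_n$ converges locally to a tree and has uniformly integrable degrees, then the free energy per vertex converges to the Bethe prediction, for all $N\geq 2$, $\beta>0$ and $h\geq 0$. This confirms the replica symmetric formula for the XY and Heisenberg ferromagnets on Erd\H{o}s--R\'enyi and random regular graphs. On these graphs we also determine the critical temperature and show that the spontaneous magnetization is continuous there. Furthermore, the Bethe approximation is a lower bound for $Z_G(\beta,h)$ on every finite graph.

The proof carries the rank $2$ approximation of Bencs, Borb\'enyi and Csikv\'ari from the random cluster model over to models with a continuous symmetry.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E)$ be a finite simple graph with $v(G)$ vertices and $e(G)$ edges. The partition function of the spin $O(N)$ model with inverse temperature $\beta>0$ and external field $h\geq 0$ is
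$$Z_G(\beta,h)=\int\exp\Big(\beta\sum_{uv\in E}\sigma_u\cdot\sigma_v+h\sum_{v\in V}s_v\Big)\prod_{v\in V}d\sigma_v.$$
Here $d\sigma$ is the uniform probability measure on the sphere $S^{N-1}$, and $s_v=\sigma_v^1$ is the first coordinate of $\sigma_v$. The cases $N=1,2,3$ are the Ising, XY and classical Heisenberg models. We always assume that $N\geq 2$.

Our subject is the limit of $\frac{1}{v(G_n)}\ln Z_{G_n}(\beta,h)$ along locally tree-like sequences. Let $(T,o)$ be a random locally finite rooted tree with $\ovd=\E\deg(o)<\infty$. We say that $(G_n)_n$ \emph{converges to} $(T,o)$ if $2e(G_n)/v(G_n)\to\ovd$ and, for every $R$, the rooted graph induced by the ball of radius $R$ around a uniform vertex of $G_n$ converges in distribution to the ball of radius $R$ around $o$. This is Benjamini--Schramm convergence with uniformly integrable degrees.

Statistical physics predicts the value of the limit. To state the prediction, let $\nu$ be the law of $\sigma^1$ for a uniform $\sigma\in S^{N-1}$. For $n\geq 1$ let
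$$\varphi_n(z)=\int_{S^{n-1}}e^{z\omega^1}d\omega\qquad\text{and}\qquad\rho_n(z)=\frac{\varphi_n'(z)}{\varphi_n(z)}=\frac{I_{n/2}(z)}{I_{n/2-1}(z)},$$
where $I_\alpha$ is the modified Bessel function. We write $\varphi=\varphi_N$ and $\rho=\rho_N$, and set
$$W(s,t)=e^{\beta st}\varphi_{N-1}\Big(\beta\sqrt{(1-s^2)(1-t^2)}\Big),\qquad (Kf)(s)=\int W(s,t)f(t)\,d\nu(t).$$
Given a rooted tree $(T,o)$, fix all spins at distance $R+1$ from $o$ to be $e_1=(1,0,\dots,0)$. As $R\to\infty$, the density of $s_o$ with respect to $\nu$ has a limit $p_T$, see Lemma~\ref{monotone}. For an edge $uv$ let $p_{u\to v}$ be this limit for the component of $u$ in $T-uv$, rooted at $u$. The Bethe functional is
$$\Psi(T,o)=\ln\int e^{hs}\prod_{u\sim o}Kp_{u\to o}\,d\nu-\frac12\sum_{u\sim o}\ln\int p_{o\to u}\,Kp_{u\to o}\,d\nu.$$
Our main result says that the prediction is correct at every temperature.

\begin{Th}\label{main}
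Let $N\geq 2$, $\beta>0$ and $h\geq 0$. If $(G_n)_n$ converges to the random tree $(T,o)$, then
$$\lim_{n\to\infty}\frac{1}{v(G_n)}\ln Z_{G_n}(\beta,h)=\Phi(\beta,h),\qquad\text{where}\quad\Phi(\beta,h):=\E\,\Psi(T,o).$$
In particular, this limit holds in probability for random $d$-regular graphs and for the Erd\H{o}s--R\'enyi graphs $G(n,c/n)$, with $T$ the $d$-regular tree and the Poisson$(c)$ Galton--Watson tree, respectively.
\end{Th}

One of the two inequalities holds for all graphs, without an error term. Let $T_G(v)$ be the universal covering tree of the component of $v$, rooted at a lift of $v$. The Bethe approximation of $\ln Z_G(\beta,h)$ is
$$B_G(\beta,h)=\sum_{v\in V}\Psi(T_G(v)).$$

\begin{Th}\label{lower-bound}
Every graph $G$ satisfies $\ln Z_G(\beta,h)\geq B_G(\beta,h)$. If $G$ has maximum degree at most $\Delta$ and at least $\varepsilon v(G)$ cycles of length at most $g$, then
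$$\ln Z_G(\beta,h)\geq B_G(\beta,h)+\delta v(G)$$
for some $\delta=\delta(N,\beta,h,\Delta,\varepsilon,g)>0$.
\end{Th}

Finally, we describe the phase transition. The spontaneous magnetization $M(\beta)$ is the right derivative of $\Phi(\beta,h)$ at $h=0$.

\begin{Th}\label{phase-transition}
Suppose that the limit in Theorem~\ref{main} is a Galton--Watson tree with mean offspring number $\kappa<\infty$, where the root may have a different offspring law with mean $\ovd>0$.\\
(i) If $\kappa\rho(\beta)\leq 1$, then $M(\beta)=0$ and $\Phi(\beta,0)=\frac{\ovd}{2}\ln\varphi(\beta)$.\\
(ii) If $\kappa\rho(\beta)>1$, then $M(\beta)>0$.\\
(iii) If $\kappa\rho(\beta_c)=1$, then $M$ is continuous at $\beta_c$.
\end{Th}

Here $\kappa=d-1$ for random $d$-regular graphs and $\kappa=c$ for $G(n,c/n)$.

\subsection{Related works.}
For the Ising model the Bethe formula is due to Dembo and Montanari \cite{DM}, and Dembo, Montanari and Sun \cite{DMS} extended it to general limit trees. The Potts model on regular graphs of even degree was solved by Dembo, Montanari, Sly and Sun \cite{DMSS}. Bencs, Borb\'enyi and Csikv\'ari \cite{BBC} treated all degrees and all real $q\geq 2$ by their rank $2$ approximation. That method was developed further, still for the Potts and random cluster models, by Can and van der Hofstad \cite{CH} and by Du and Zhou \cite{DZ}. Montanari and Ren \cite{MR} recently proved convergence of Ising free energies under a spectral condition. Inequalities like Theorem~\ref{lower-bound} were proved by Ruozzi for log-supermodular models \cite{Ru1} and for the ferromagnetic Potts model \cite{Ru2}. All these results concern discrete spins.

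For vector spins on $G(n,c/n)$ the formula of Theorem~\ref{main} was derived by the replica method by Coolen et al.\ \cite[equations (16) and (18)]{Co}. They locate the ferromagnetic transition for $N=2,3$ by a bifurcation analysis, which does not exclude an earlier discontinuous transition. We know of no earlier proof of Theorem~\ref{main} for any $N\geq 2$. For random regular graphs one can discretize the sphere and apply the second moment theorem of Galanis, \v{S}tefankovi\v{c}, Vigoda and Yang \cite{GSVY}. This expresses the limit as a variational problem, but it does not identify the optimizer, and it covers neither deterministic nor irregular graphs.

On trees of bounded degree, Pemantle and Steif \cite{PS} showed that arbitrarily weak boundary fields start to influence the root when $\rho(\beta)$ times the branching number passes $1$. For such trees, the tree statement behind Theorem~\ref{phase-transition}(ii) is essentially theirs.

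The usual Ising tools do not carry over to general $N$. Ginibre's inequality \cite{Gi} holds for $N=2$, but Sylvester \cite{Sy} showed that it fails for $N\geq 3$. The classical Lee--Yang theorems \cite{DN,LS} cover isotropic interactions for $N\leq 3$, where they suggest another route to Theorem~\ref{main}. Kozitsky \cite{Ko} proved the Lee--Yang property on paths for even $N$. We need information on zeros only on trees, and we prove what we use.

\subsection{Plan of the paper.}
The approximation of \cite{BBC} has two halves. First, one color of the Potts model is singled out, and the interaction among the other $q-1$ colors is replaced by its average. This can only decrease the partition function. Second, a graph of large girth has few large clusters, so giving the distinguished color to all of them costs little.

We use the coordinates of $\mathbb{R}^N$ as colors. Singling out the first coordinate and averaging the interaction among the others gives a model with spins in $[-1,1]$ and kernel $W$. Its partition function is at most $Z_G$. Unlike the $O(N)$ model, it satisfies Ginibre's inequality for every $N$. This bounds its magnetization from above by that of a tree with fixed boundary spins.

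In the second half, clusters are replaced by the loops of a graphical expansion. A slight anisotropy forces most long loops to have the first color, and it hardly changes the free energy. This bounds the magnetization from below by that of a tree with free boundary. We then show that the two boundary conditions have the same limit on every tree when $h>0$. As in \cite{DM}, matching local bounds can be integrated to give the free energy.

\bigskip

\noindent\textbf{Notations.} We write $r_v=\sqrt{1-s_v^2}$ and $\HH=\{z\in\mathbb{C}:\operatorname{Re}z>0\}$. In a rooted tree, $|v|$ is the depth of $v$, $c(v)$ is its number of children, and $T_R$ is the ball of radius $R$ around the root. The moments of a density $p$ are the numbers $\int s^kp\,d\nu$. Note that $W(s,t)$ is the average of $e^{\beta\sigma\cdot\tau}$ given $\sigma^1=s$ and $\tau^1=t$. In particular,
\begin{equation}\label{W-bounds}
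e^{-\beta}\leq e^{\beta st}\leq W(s,t)\leq e^{\beta}\qquad\text{for }s,t\in[-1,1].
\end{equation}
Since $\varphi_{N-1}$ is even, $W$ extends to an entire function.

\bigskip

\noindent\textbf{Organization.} Section~\ref{sec:approx} contains the approximations and the inequalities for general graphs. Section~\ref{sec:trees} deals with trees. Theorems~\ref{main} and~\ref{lower-bound} are proved in Section~\ref{sec:convergence}, and Theorem~\ref{phase-transition} in Section~\ref{sec:transition}. The last section contains a few remarks.

\section{Approximations}\label{sec:approx}

\subsection{Rank 1 approximation.}
For $n\geq 1$ and couplings $J_e\geq 0$ let
$$Y_G(n,J)=\int\prod_{uv\in E}e^{J_{uv}\omega_u\cdot\omega_v}\prod_{v\in V}d\omega_v,$$
where $\omega_v\in S^{n-1}$. Replacing each edge kernel by its average, which is a kernel of rank $1$, gives
$$Y_G^{(1)}(n,J)=\prod_{e\in E}\varphi_n(J_e).$$
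If $G$ is a forest, then integrating out leaves shows that $Y_G=Y^{(1)}_G$.

\begin{Lemma}\label{rank-1}
We have $Y_G(n,J)\geq Y_G^{(1)}(n,J)$. More precisely, if $C_1,\dots,C_m$ are vertex-disjoint cycles of $G$, then
$$Y_G(n,J)\geq Y_G^{(1)}(n,J)\prod_{i=1}^m\Big(1+\prod_{e\in C_i}\rho_n(J_e)\Big).$$
\end{Lemma}

\begin{proof}
First let $n\geq 2$, and let $P_k$ be the Gegenbauer polynomials of $S^{n-1}$, normalized by $P_k(1)=1$. We claim that
\begin{equation}\label{gegenbauer}
\langle P_k(\omega_u\cdot\omega_v)\rangle\geq 0
\end{equation}
for any two vertices of any graph, where $\langle\cdot\rangle$ is the Gibbs expectation. Put $\zeta=\omega^1+i\omega^2$. The function $\zeta^k$ is a spherical harmonic of degree $k$. Hence the average of $\zeta_u^k\overline{\zeta}_v^{\,k}$ over simultaneous orthogonal transformations of the spins is a positive multiple of $P_k(\omega_u\cdot\omega_v)$. The Gibbs measure is invariant under these transformations, so it suffices to show that $\langle\zeta_u^k\overline{\zeta}_v^{\,k}\rangle\geq 0$. For this, expand the exponentials using
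$$\omega_a\cdot\omega_b=\tfrac12\big(\zeta_a\overline{\zeta}_b+\overline{\zeta}_a\zeta_b\big)+\sum_{i\geq 3}\omega_a^i\omega_b^i.$$
All coefficients are non-negative. Every monomial in $\zeta,\overline{\zeta},\omega^3,\dots,\omega^n$ is either a non-negative function or has integral $0$ by symmetry. This proves \eqref{gegenbauer}.

We have $P_0=1$ and $P_1(t)=t$, and for $k\geq 1$ the polynomial $tP_k(t)$ is a convex combination of $P_{k-1}$ and $P_{k+1}$. Therefore $e^{Jt}=\sum_kc_kP_k(t)$ uniformly on $[-1,1]$, with $c_k\geq 0$. Orthogonality gives $c_0=\varphi_n(J)$ and $c_1=n\varphi_n'(J)$. So for an edge $e=uv$ we get
\begin{equation}\label{add-edge}
\frac{Y_G}{Y_{G-e}}=\big\langle e^{J_e\omega_u\cdot\omega_v}\big\rangle_{G-e}\geq\varphi_n(J_e)\big(1+n\rho_n(J_e)\langle\omega_u\cdot\omega_v\rangle_{G-e}\big)\geq\varphi_n(J_e).
\end{equation}
This also holds for $n=1$. In that case the first inequality is an identity, and the second follows by expanding the exponentials.

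Now build $G$ edge by edge, starting with the cycles. Just before a cycle is closed, its vertices form a path component, and the two ends satisfy $\langle\omega_u\cdot\omega_v\rangle=\prod\rho_n(J_e)$, the product being taken along the path. Multiplying the inequalities \eqref{add-edge} gives the lemma.
\end{proof}

\subsection{One-component approximation.}
We will need a slightly more general model. The field may take a different value $h_v\geq 0$ at each vertex, and for $\theta\in[0,1]$ the scalar product may be replaced by
$$\sigma_u^1\sigma_v^1+\theta\sum_{i\geq 2}\sigma_u^i\sigma_v^i.$$
We denote the partition function and the expectation by $Z_{G,\theta}$ and $\langle\cdot\rangle_{G,\theta}$, and we omit $\theta$ when it is $1$. Clearly
\begin{equation}\label{theta}
|\ln Z_G-\ln Z_{G,\theta}|\leq\beta(1-\theta)e(G).
\end{equation}
A uniform spin can be written as $\sigma_v=(s_v,r_v\omega_v)$, where $\omega_v$ is uniform on $S^{N-2}$ and independent of $s_v$. Thus
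\begin{equation}\label{recursion}
Z_{G,\theta}=\int\prod_{v}e^{h_vs_v}\prod_{uv\in E}e^{\beta s_us_v}\;Y_G\big(N-1,(\theta\beta r_ur_v)_{uv\in E}\big)\prod_vd\nu(s_v).
\end{equation}
This corresponds to the recursion from $q$ to $q-1$ in \cite{BBC}. Replacing $Y_G$ by $Y_G^{(1)}$, we obtain
$$Z^{(2)}_{G,\theta}=\int\prod_ve^{h_vs_v}\prod_{uv\in E}W_\theta(s_u,s_v)\prod_vd\nu(s_v),\qquad W_\theta(s_u,s_v)=e^{\beta s_us_v}\varphi_{N-1}(\theta\beta r_ur_v).$$
We call this the \emph{one-component approximation}, and write $[\,\cdot\,]_{G,\theta}$ for its expectation. If $G$ is a forest, then $(s_v)_{v\in V}$ has the same law in the two models.

\begin{Lemma}\label{rank-2}
We have $Z_G(\beta,h)\geq Z_G^{(2)}(\beta,h)$. If $G$ has maximum degree at most $\Delta$ and at least $\varepsilon v(G)$ cycles of length at most $g$, then $Z_G(\beta,h)\geq e^{\delta v(G)}Z_G^{(2)}(\beta,h)$ for some $\delta=\delta(N,\beta,h,\Delta,\varepsilon,g)>0$.
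\end{Lemma}

\begin{proof}
The first claim follows from \eqref{recursion} and Lemma~\ref{rank-1}. For the second, choose greedily $m\geq\varepsilon'v(G)$ vertex-disjoint cycles $C_i$ of length at most $g$, where $\varepsilon'=\varepsilon'(\Delta,\varepsilon,g)>0$. By Lemma~\ref{rank-1} and Jensen's inequality,
$$\ln\frac{Z_G}{Z_G^{(2)}}\geq\sum_{i=1}^m\Big[\ln\Big(1+\prod_{uv\in C_i}\rho_{N-1}(\beta r_ur_v)\Big)\Big]_G.$$
By \eqref{W-bounds}, the joint density of the variables $s_v$, $v\in C_i$, with respect to the product measure is at least $e^{-2(h+\beta\Delta)g}$. So each term is bounded below by a positive constant.
\end{proof}

\subsection{Two copies of the approximation.}
We now apply the duplication method of Ginibre \cite{Gi}.

\begin{Def}
A continuous function on $[-1,1]$ is \emph{admissible} if its even part and its odd part are both non-negative and non-decreasing on $[0,1]$. Let $\cC$ be the uniform closure of the non-negative linear combinations of products $\prod_if_i(s_{v_i})$, where the $f_i$ are admissible and the vertices $v_i$ may repeat.
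\end{Def}

The cone $\cC$ is closed under products. It contains all polynomials with non-negative coefficients, and hence the functions $e^{zs_v}$ with $z\geq 0$.

A \emph{$2$-lift} of $G$ has two vertices $v,v'$ for each $v\in V$. For each $uv\in E$ it has either the edges $uv,u'v'$ or the edges $uv',u'v$.

\begin{Lemma}\label{ginibre}
Let $\theta\in[0,1]$ and let all fields be non-negative.\\
(a) If $P,Q\in\cC$, then $[P]_{G,\theta}\geq 0$ and $[PQ]_{G,\theta}\geq[P]_{G,\theta}[Q]_{G,\theta}$. In particular, $[P]_{G,\theta}$ is non-decreasing in each field.\\
(b) If $G'$ is a $2$-lift of $G$, then $Z^{(2)}_{G'}(\beta,h)\leq Z^{(2)}_G(\beta,h)^2$.
\end{Lemma}

\begin{proof}
Take two variables $s_v,s_v'$ at each vertex, with law $\nu\otimes\nu$. Put $x_v=\sgn(s_v+s_v')$ and $y_v=\sgn(s_v-s_v')$. These signs are $\pm1$ almost everywhere. Call a function \emph{invariant} if, for each vertex $v$ separately, it is unchanged by the maps
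$$(s_v,s_v')\mapsto(s_v',s_v)\qquad\text{and}\qquad(s_v,s_v')\mapsto(-s_v,-s_v').$$
Let $\cK$ consist of the finite sums of terms of the following form: a bounded, non-negative, invariant function times a product of some of the signs $x_v,y_v$. Then $\cK$ is closed under products. Every member of $\cK$ has a non-negative integral, because the two maps preserve the measure and each of $x_v$, $y_v$, $x_vy_v$ is reversed by one of them.

Call a pair $(U,U')$ \emph{good} if $U+U'\in\cK$ and $U-U'\in\cK$. Sums of good pairs are good. So are products, since
$$UX\pm U'X'=\tfrac12(U+U')(X\pm X')+\tfrac12(U-U')(X\mp X').$$
We need three kinds of good pairs.

First, $(f(s_v),f(s_v'))$ is good if $f$ is admissible. Indeed, if $f$ is even, then the sum and the difference have signs $1$ and $x_vy_v$. If $f$ is odd, then they have signs $x_v$ and $y_v$. In all cases the absolute values are invariant.

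Second, the pair $\big(e^{\beta(s_us_v+s_u's_v')},e^{\beta(s_us_v'+s_u's_v)}\big)$ is good. It equals $(e^{a+b},e^{a-b})$, where
$$a=\tfrac{\beta}{2}(s_u+s_u')(s_v+s_v')\qquad\text{and}\qquad b=\tfrac{\beta}{2}(s_u-s_u')(s_v-s_v').$$
Here $|a|$ and $|b|$ are invariant, $e^a=\cosh|a|+x_ux_v\sinh|a|$ and $e^{\pm b}=\cosh|b|\pm y_uy_v\sinh|b|$.

Third, let $\psi(z)=\varphi_{N-1}(\theta\beta z)$ and consider the pair
$$\big(\psi(r_ur_v)\psi(r_u'r_v'),\ \psi(r_ur_v')\psi(r_u'r_v)\big).$$
Its sum is positive and invariant, and the absolute value of its difference is invariant. Since $\psi$ has non-negative Taylor coefficients, $t\mapsto\ln\psi(e^t)$ is convex. Hence the difference is zero or has the sign of $(r_u-r_u')(r_v-r_v')$, which is $x_uy_ux_vy_v$. So this pair is good too.

Multiplying the last two pairs, we find $S_e,A_e\in\cK$ for each edge $e=uv$ such that
$$W_\theta(s_u,s_v)W_\theta(s_u',s_v')=S_e+A_e,\qquad W_\theta(s_u,s_v')W_\theta(s_u',s_v)=S_e-A_e.$$
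The function $X=\prod_ve^{h_v(s_v+s_v')}$ is also in $\cK$, and therefore so is the weight $X\prod_e(S_e+A_e)$ of two independent copies of the model.

It suffices to prove (a) when $P$ and $Q$ are products of admissible functions. Then $P(s)+P(s')$ and $(P(s)-P(s'))(Q(s)-Q(s'))$ are in $\cK$, and integrating them against this weight gives the two inequalities. Taking $Q=e^{zs_v}$ gives the monotonicity in the fields.

For (b), observe that $Z^{(2)}_{G'}=\int X\prod_e(S_e\pm A_e)$, with signs determined by the lift. After expanding the product, each term is, up to sign, the integral of a member of $\cK$. So the sum is largest when all signs are $+$, and then it equals $(Z_G^{(2)})^2$.
\end{proof}

\subsection{Long loops.}
Lemma~\ref{ginibre} does not show that deleting edges decreases the magnetization, because the factor $\varphi_{N-1}(\beta r_ur_v)$ decreases in $|s_u|$. The next theorem is our substitute for that monotonicity. It concerns the vector model itself.

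\begin{Th}\label{loops}
Let $\theta\in(0,1)$ and $\ell\geq 1$, and suppose that the ball of radius $R+\ell$ around $o$ induces a tree in $G$. Let $B$ be the tree induced by the ball of radius $R$, and let $D$ be the number of edges with exactly one endpoint in $B$. Then
$$\langle s_o\rangle_{G,\theta}\geq\langle s_o\rangle_{B,\theta}-N\beta D\theta^{\ell}.$$
Moreover, $\langle s_v\rangle_{G,\theta}\geq 0$ for every vertex of every graph.
\end{Th}

\begin{proof}
We use the standard loop expansion of the $O(N)$ model, see \cite{BFS,BU}. Expand all exponentials in $Z_{G,\theta}$. A term consists of $m_e$ labelled \emph{links} on each edge $e$, each with a color in $\{1,\dots,N\}$, and $k_v$ labelled \emph{stubs} of color $1$ at each vertex $v$. For even $p$ put $N_p=N(N+2)\cdots(N+p-2)$, with $N_0=1$. Wick's formula on the sphere states that
\begin{equation}\label{wick}
\int\sigma^{i_1}\cdots\sigma^{i_p}\,d\sigma=\frac{1}{N_p}\,\#\{\text{perfect matchings of }\{1,\dots,p\}\text{ that pair equal indices}\}.
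\end{equation}
For odd $p$ the integral is $0$.

A \emph{configuration} is a choice of links and stubs together with, at each vertex $v$, a perfect matching of the $p_v$ link ends and stubs at $v$ in which matched items have the same color. By \eqref{wick}, $Z_{G,\theta}$ is the sum over all configurations of the weights
$$\theta^{\#\{\text{links not of color }1\}}\prod_e\frac{\beta^{m_e}}{m_e!}\prod_v\frac{h_v^{k_v}}{k_v!\,N_{p_v}}.$$
The matchings arrange the links into closed loops and into paths joining two stubs. Each of these has a single color, and the paths have color $1$. The quantity $Z_{G,\theta}\langle s_o\rangle_{G,\theta}$ is the same sum with one additional stub of weight $1$ at $o$. In particular, it is non-negative, which proves the last claim.

An \emph{excursion} is a segment of a loop or path that has both ends in $B$, uses no edge of $B$, and has all its inner vertices outside $B$. It is \emph{crossing} if its ends are different vertices. A crossing excursion has at least $\ell$ links. Otherwise it would stay in the tree induced by the ball of radius $R+\ell$, where every walk between two different vertices of $B$ uses an edge of $B$.

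Let $Z'$ be the total weight of the configurations in which every crossing excursion has color $1$. Let $Z_o'$ be the corresponding sum with the additional stub. We claim that
\begin{equation}\label{two-claims}
\frac{Z'}{Z_{G,\theta}}\geq 1-N\beta D\theta^{\ell}\qquad\text{and}\qquad\frac{Z_o'}{Z'}\geq\langle s_o\rangle_{B,\theta}.
\end{equation}
Since $\langle s_o\rangle_{G,\theta}\geq Z_o'/Z_{G,\theta}$ and $0\leq\langle s_o\rangle_{B,\theta}\leq 1$, these inequalities imply the theorem.

To prove the first one, choose a configuration with probability proportional to its weight. Given everything except the colors, a loop with $k\geq\ell$ links fails to have color $1$ with probability
$$\frac{(N-1)\theta^k}{1+(N-1)\theta^k}\leq N\theta^\ell.$$
The number of loops containing a crossing excursion is at most the number of links on the $D$ edges leaving $B$. Differentiating with respect to the coupling of a single edge $uv$ gives
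$$\E\,m_{uv}=\beta\Big\langle\sigma_u^1\sigma_v^1+\theta\sum_{i\geq2}\sigma_u^i\sigma_v^i\Big\rangle_{G,\theta}\leq\beta.$$
The first inequality now follows from the union bound.

For the second one, consider the \emph{outer data}: the links on edges not in $B$, and the stubs and matchings at vertices not in $B$. The restriction defining $Z'$ involves only these data and their colors. Sum over everything else, using \eqref{wick} backwards at the vertices of $B$. We get
$$Z'=Z_{B,\theta}\langle Q\rangle_{B,\theta}\qquad\text{and}\qquad Z_o'=Z_{B,\theta}\langle s_oQ\rangle_{B,\theta},$$
where $Q$ is a sum over the uncolored outer data. After summing over the allowed colors, each term of $Q$ is a non-negative constant times a product of the following factors:
\begin{itemize}
\item $s_a$ for a segment joining a stub to a vertex $a\in B$;
\item $s_as_b$ for a crossing excursion from $a$ to $b$;
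\item $s_a^2+\theta^k(1-s_a^2)=\theta^k+(1-\theta^k)s_a^2$ for an excursion with $k$ links from $a$ back to $a$.
\end{itemize}
Loops and paths that avoid $B$ contribute only to the constant. The series converges uniformly, because there are at most $N_{p_v}$ matchings at $v$ and at most $N$ colors for each link. All its terms are polynomials with non-negative coefficients in the variables $s_a$, so $Q\in\cC$.

As $B$ is a tree, $\langle\cdot\rangle_{B,\theta}$ and $[\,\cdot\,]_{B,\theta}$ agree on functions of the first coordinates. Lemma~\ref{ginibre}(a) gives $\langle s_oQ\rangle_{B,\theta}\geq\langle s_o\rangle_{B,\theta}\langle Q\rangle_{B,\theta}$, which is the second inequality in \eqref{two-claims}.
\end{proof}

\section{The model on trees}\label{sec:trees}

In this section $\theta=1$. Define the entire function $F$ by $F(z^2)=\varphi(z)$. The product formula for Bessel functions gives
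\begin{equation}\label{product}
F(z)=\prod_{k\geq 1}\Big(1+\frac{z}{j_k^2}\Big),
\end{equation}
where the $j_k$ are the positive zeros of the Bessel function $J_{N/2-1}$. Since $(Kf)(\sigma^1)=\int e^{\beta\sigma\cdot\tau}f(\tau^1)\,d\tau$, we have
\begin{equation}\label{symbol}
K(e^{\zeta\,\cdot})(s)=F(\beta^2+\zeta^2+2\beta\zeta s).
\end{equation}
For real $\zeta$ and $s\in[-1,1]$ the argument of $F$ is $|\beta\sigma+\zeta e_1|^2$. The identity extends to all complex $s,\zeta$ by analyticity.

On a finite rooted tree with fields $h_v$, define
\begin{equation}\label{tree-recursion}
f_v(s)=e^{h_vs}\prod_{u\text{ child of }v}(Kf_u)(s).
\end{equation}
For real fields, the density of $s_o$ is proportional to $f_o$.

\subsection{Free and fixed boundary.}
Let $(T,o)$ be a locally finite rooted tree and let $z\geq 0$. Put the field $h+zc(v)$ on each vertex $v$ of depth $R$, and the field $h$ on the other vertices of $T_R$. Let $p_R^z$ be the resulting density of $s_o$. Thus $z=0$ is the free boundary condition. As $W(s,1)=e^{\beta s}$, the choice $z=\beta$ amounts to fixing the spins of depth $R+1$ to be $e_1$.

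\begin{Lemma}\label{monotone}
Let $h\geq 0$.\\
(a) The moments of $p_R^0$ are non-decreasing in $R$, those of $p_R^\beta$ are non-increasing in $R$, and the former are at most the latter.\\
(b) Both sequences converge locally uniformly on $\mathbb{C}$. The limit $p_T=\lim_Rp_R^\beta$ is proportional to $e^{hs}\prod_{u\sim o}Kp_{u\to o}$.\\
(c) The moments of $p_T$ are right-continuous in $h$ at $h=0$.\\
(d) If the ball of radius $R+1$ around $o$ in a graph $G$ induces the tree $T_{R+1}$, then $[s_o]_G\leq\int s\,p_R^\beta\,d\nu$.
\end{Lemma}

\begin{proof}
We apply Lemma~\ref{ginibre}(a) with $P=s_o^k$. Passing from $p_R^0$ to $p^0_{R+1}$ multiplies the weight on $T_R$ by $\prod_{|v|=R}g(s_v)^{c(v)}$, where
\begin{equation}\label{g}
g(s)=F(\beta^2+h^2+2\beta hs).
\end{equation}
This product is in $\cC$, so the moments do not decrease. Sending the fields at distance $R+1$ to infinity fixes those spins to be $1$, and it does not decrease the moments either. This gives (d) and the monotonicity for $p_R^\beta$. The last claim of (a) is monotonicity in $z$.

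By (a), the two sequences of laws converge weakly. Apply this to the subtrees of the children of $o$. The operator $K$ turns weak convergence of laws into locally uniform convergence, so (b) follows from \eqref{tree-recursion}. Finally, each moment of $p_T$ is an infimum of continuous non-decreasing functions of $h$, which gives (c).
\end{proof}

\subsection{Zeros.}
Let $\cH$ be the set of locally uniform limits on $\mathbb{C}$ of complex polynomials with no zero in $\HH$. It is closed under products and locally uniform limits. It contains $e^{\zeta s}=\lim(1+\zeta s/n)^n$ whenever $\operatorname{Re}\zeta\geq 0$. The proof of the next lemma follows the method of Lieb and Sokal \cite{LS}; see also Borcea and Br\"and\'en \cite{BB}.

\begin{Lemma}\label{zeros}
Let $f\in\cH$ be not identically zero.\\
(a) We have $f(1)\neq 0$ and $|f(s)|\leq|f(1)|$ for $s\in[-1,1]$.\\
(b) The function $Kf$ is in $\cH$ and is not identically zero.
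\end{Lemma}

\begin{proof}
If $\operatorname{Re}a\leq 0$ and $s\in[-1,1]$, then $|s-a|\leq|1-a|$. This gives the inequality in (a) for polynomials, and then for their limits. If $f(1)=0$, then $f$ would vanish on $[-1,1]$, and hence everywhere.

For (b), let
$$F_n(s,\zeta)=\prod_{k=1}^n\Big(1+\frac{\beta^2+\zeta^2+2\beta\zeta s}{j_k^2}\Big).$$
This polynomial has no zero in $\HH\times\HH$. Indeed, its $k$-th factor multiplied by $j_k^2/\zeta$ equals $(j_k^2+\beta^2)/\zeta+\zeta+2\beta s$, which has positive real part.

If a non-constant polynomial $q$ has no zero in $\HH$, then $\operatorname{Re}(q'/q)>0$ on $\HH$. So $q'-aq$ has no zero in $\HH$ when $\operatorname{Re}a\leq 0$. Now let $f$ be a polynomial with no zero in $\HH$, and let $2n>\deg f$. Applying this observation once for each linear factor of $f$, we see that $f(\partial_\zeta)F_n(s,\zeta)\neq 0$ for $s,\zeta\in\HH$. Let $n\to\infty$ and then $\zeta\to0$. By \eqref{product} and \eqref{symbol} the limit is $(Kf)(s)$, locally uniformly in $s$. Hence $Kf\in\cH$. The same follows for all $f\in\cH$ by taking limits.

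Finally, $Kf$ is not identically zero, since
$$\int\overline{f}\,Kf\,d\nu=\sum_{\alpha\in\mathbb{Z}_{\geq0}^N}\frac{\beta^{|\alpha|}}{\alpha!}\Big|\int\sigma^\alpha f(\sigma^1)\,d\sigma\Big|^2>0.\qedhere$$
\end{proof}

Suppose that the fields on a finite tree depend holomorphically on a parameter and have non-negative real parts. By \eqref{tree-recursion} and Lemma~\ref{zeros}, the \emph{normalized root function} $f_o/f_o(1)$ is then a holomorphic function of the parameter, with values in the closed unit ball of $C[-1,1]$. This bound depends neither on the size of the tree nor on its degrees.

\subsection{Agreement of the two limits.}

\begin{Th}\label{uniqueness}
Let $h>0$. On every locally finite rooted tree we have $\lim_Rp_R^0=p_T$. Moreover, $h\mapsto p_T$ is a real analytic map from $(0,\infty)$ to $C[-1,1]$.
\end{Th}

\begin{proof}
All Taylor coefficients of the function $g$ in \eqref{g} are positive. So on $[0,1]$ its odd part has a positive first derivative, and its even part is positive and has a positive second derivative. These properties persist for $e^{-zs}g(s)$ if $0\leq z\leq\varepsilon$, for some $\varepsilon=\varepsilon(N,\beta,h)>0$. For such $z$ the function $e^{-zs}g(s)$ is therefore admissible.

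Multiplying the weight that defines $p_R^z$ by $\prod_{|v|=R}(e^{-zs_v}g(s_v))^{c(v)}$ turns $p_R^z$ into $p_{R+1}^0$. Thus Lemma~\ref{ginibre}(a) gives
\begin{equation}\label{squeeze}
\int s^kp_R^0\,d\nu\leq\int s^kp_R^z\,d\nu\leq\int s^kp_{R+1}^0\,d\nu\qquad(0\leq z\leq\varepsilon).
\end{equation}
Let $\alpha_k$ be the common limit of the two outer terms. For $z\in\HH$ let $g_{R,z}$ be the normalized root function of $T_R$, with the same fields as in the definition of $p_R^z$. Put
$$u_R(z)=\int(s^k-\alpha_k)\,g_{R,z}(s)\,d\nu(s).$$
The functions $u_R$ are holomorphic on $\HH$ and bounded by $2$. By \eqref{squeeze} they tend to $0$ on $(0,\varepsilon]$. Vitali's theorem shows that they tend to $0$ on all of $\HH$, in particular at $z=\beta$. By \eqref{W-bounds} we have $g_{R,\beta}\geq e^{-2h-2\beta\deg(o)}$ on $[-1,1]$. So we may divide by $\int g_{R,\beta}\,d\nu$, and we find that the $k$-th moment of $p_R^\beta$ tends to $\alpha_k$. This proves the first claim.

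For the second, consider the normalized root function of $T_R$ with the same field $h\in\HH$ at every vertex. These are uniformly bounded holomorphic maps from $\HH$ to $C[-1,1]$. For real $h>0$ they converge in norm to $p_T/p_T(1)$. By Vitali's theorem for Banach space valued functions, they converge on $\HH$ to a holomorphic limit. Dividing this limit by its integral gives $p_T$.
\end{proof}

Write $m_h(T)=\int s\,p_T\,d\nu$. For $h>0$, Theorem~\ref{uniqueness} shows that each moment of $p_T$ is both a supremum and an infimum of functions depending only on a finite ball around the root. Hence $m_h$ and $\Psi$ are continuous in the local topology on rooted trees. For all $h\geq 0$, \eqref{W-bounds} gives
\begin{equation}\label{psi-bound}
|\Psi(T,o)|\leq h+2\beta\deg(o).
\end{equation}

\subsection{The Bethe approximation.}

\begin{Lemma}\label{bethe}
For every graph $G$ and every $h>0$ we have
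$$\frac{\partial}{\partial h}B_G(\beta,h)=\sum_{v\in V}m_h(T_G(v))$$
and
$$\big|B_G(\beta,h)-v(G)\ln\varphi(h)-\beta e(G)\big|\leq2\beta e(G)\big(1-\rho(h)^2\big).$$
\end{Lemma}

\begin{proof}
All lifts of a directed edge of $G$ to the covering tree carry the same density, which we denote by $p_{u\to v}$. Since $W$ is symmetric, we have $B_G=\sum_v\ln z_v-\sum_{uv\in E}\ln z_{uv}$, where
$$z_v=\int e^{hs}\prod_{u\sim v}Kp_{u\to v}\,d\nu\qquad\text{and}\qquad z_{uv}=\int p_{v\to u}\,Kp_{u\to v}\,d\nu.$$
By Theorem~\ref{uniqueness} we may differentiate in $h$. By Lemma~\ref{monotone}(b), $p_{v\to u}$ is proportional to $e^{hs}\prod_{w\sim v,\,w\neq u}Kp_{w\to v}$. Hence the derivative $\dot p_{u\to v}$ contributes
$$\frac{1}{z_{uv}}\int p_{v\to u}\,K\dot p_{u\to v}\,d\nu$$
both to the derivative of $\ln z_v$ and to that of $\ln z_{uv}$. These terms cancel. What remains comes from the factors $e^{hs}$, and it equals $\sum_vm_h(T_G(v))$.

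By Lemma~\ref{monotone}(a), the mean of each $p_{u\to v}$ is at least $\rho(h)$, the mean for an isolated vertex. So \eqref{W-bounds} and Jensen's inequality give
$$\beta\rho(h)^2\deg(v)\leq\ln z_v-\ln\varphi(h)\leq\beta\deg(v)\qquad\text{and}\qquad\beta\rho(h)^2\leq\ln z_{uv}\leq\beta.$$
Summing these inequalities gives the second claim.
\end{proof}

\section{Convergence of $Z_{G_n}(\beta,h)$}\label{sec:convergence}

We prove Theorem~\ref{main} in the following slightly stronger form.

\begin{Th}\label{convergence}
If $(G_n)_n$ converges to $(T,o)$, then for all $\beta>0$ and $h\geq 0$ we have
$$\lim_{n\to\infty}\frac{\ln Z_{G_n}(\beta,h)}{v(G_n)}=\lim_{n\to\infty}\frac{\ln Z^{(2)}_{G_n}(\beta,h)}{v(G_n)}=\lim_{n\to\infty}\frac{B_{G_n}(\beta,h)}{v(G_n)}=\Phi(\beta,h).$$
\end{Th}

\begin{proof}
First let $0<h<H$, and put
$$A(H)=\ln\varphi(H)+\frac{\beta\ovd}{2}\qquad\text{and}\qquad\eta(H)=\beta\ovd\big(1-\rho(H)^2\big).$$
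Then $\eta(H)\to0$ as $H\to\infty$.

If the ball of radius $R$ around $v$ induces a tree, then it is isomorphic to the ball of radius $R$ in $T_{G_n}(v)$. So for a uniform vertex $v$, the tree $T_{G_n}(v)$ converges in distribution to $(T,o)$. The function $\Psi$ is continuous and satisfies \eqref{psi-bound}, and the degrees are uniformly integrable. Hence $B_{G_n}/v(G_n)\to\Phi$. Lemma~\ref{bethe} now gives
\begin{equation}\label{integral}
\Phi(\beta,H)-\Phi(\beta,h)=\int_h^H\E\,m_t(T)\,dt\qquad\text{and}\qquad|\Phi(\beta,H)-A(H)|\leq\eta(H).
\end{equation}

\emph{Lower bound.} Apply Lemma~\ref{monotone}(d) with the field $t$, and let first $n\to\infty$ and then $R\to\infty$. We get
$$\limsup_{n\to\infty}\frac{1}{v(G_n)}\sum_v[s_v]_{G_n}\leq\E\,m_t(T).$$
The sum on the left is the derivative of $\ln Z^{(2)}_{G_n}(\beta,t)$ in $t$. Also, \eqref{W-bounds} and Jensen's inequality give $\ln Z_G^{(2)}(\beta,H)\geq v(G)\ln\varphi(H)+\beta\rho(H)^2e(G)$. By Fatou's lemma and \eqref{integral},
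$$\liminf_{n\to\infty}\frac{\ln Z^{(2)}_{G_n}(\beta,h)}{v(G_n)}\geq A(H)-\eta(H)-\int_h^H\E\,m_t(T)\,dt\geq\Phi(\beta,h)-2\eta(H).$$

\emph{Upper bound.} Fix $\theta\in(0,1)$ and $R$, and let $D$ be the number of edges of $T$ leaving $T_R$. For every field $t$ and every $\ell$, Theorem~\ref{loops} gives
$$\liminf_{n\to\infty}\frac{1}{v(G_n)}\sum_v\langle s_v\rangle_{G_n,\theta}\geq\E\max\big\{0,\langle s_o\rangle_{T_R,\theta}-N\beta D\theta^\ell\big\}.$$
As $\ell\to\infty$, the right-hand side tends to $\E\langle s_o\rangle_{T_R,\theta}$. Since $\ln Z_{G,\theta}(\beta,H)\leq v(G)\ln\varphi(H)+\beta e(G)$, Fatou's lemma and \eqref{theta} yield
$$\limsup_{n\to\infty}\frac{\ln Z_{G_n}(\beta,h)}{v(G_n)}\leq\frac{\beta(1-\theta)\ovd}{2}+A(H)-\int_h^H\E\langle s_o\rangle_{T_R,\theta}\,dt,$$
where the integrand is taken at the field $t$. Now let $\theta\to1$, and afterwards $R\to\infty$. The tree $T_R$ is finite, so the first limit replaces $\langle s_o\rangle_{T_R,\theta}$ by the mean of $p_R^0$. By Theorem~\ref{uniqueness}, the second limit replaces this by $m_t(T)$. Both steps use bounded convergence. By \eqref{integral} we get
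$$\limsup_{n\to\infty}\frac{\ln Z_{G_n}(\beta,h)}{v(G_n)}\leq\Phi(\beta,h)+\eta(H).$$

We have $Z^{(2)}_{G_n}\leq Z_{G_n}$ by Lemma~\ref{rank-2}. Letting $H\to\infty$ proves the theorem for $h>0$.

It remains to treat $h=0$. By Lemma~\ref{monotone}(c), $\Psi(T,o)$ is right-continuous at $h=0$ for every tree. Hence so is $B_G$, and by \eqref{psi-bound} so is $\Phi$. The functions $\ln Z_G$, $\ln Z_G^{(2)}$ and $B_G$ are therefore all $v(G)$-Lipschitz in $h\in[0,\infty)$, the last one by Lemma~\ref{bethe}. The claim follows by letting $h\to0$.
\end{proof}

For random regular and Erd\H{o}s--R\'enyi graphs, the ball frequencies and the average degree converge in probability. So every subsequence has a further subsequence along which the graphs converge almost surely, and the last statement of Theorem~\ref{main} follows.

\begin{proof}[Proof of Theorem~\ref{lower-bound}]
We use the $2$-lift method, as Csikv\'ari \cite{Cs} did for matchings. If $G$ is a forest, let $G_n=G$ for all $n$. Otherwise there is a sequence $G=G_0,G_1,\dots$ in which each graph is a $2$-lift of the previous one and the girth tends to infinity. We recall the argument, which is due to Linial. Lifting does not decrease the girth. If a graph has girth $k$ and $a$ cycles of length $k$, then a uniform random $2$-lift has $a$ such cycles in expectation, while the trivial lift has $2a$. So some $2$-lift has fewer than $a$, and we can iterate.

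In both cases $(G_n)_n$ converges to $T_G(v)$, where $v$ is a uniform vertex of $G$. By Lemma~\ref{ginibre}(b) and Theorem~\ref{convergence},
$$\frac{\ln Z_G^{(2)}(\beta,h)}{v(G)}\geq\lim_{n\to\infty}\frac{\ln Z^{(2)}_{G_n}(\beta,h)}{v(G_n)}=\frac{B_G(\beta,h)}{v(G)}.$$
Both claims now follow from Lemma~\ref{rank-2}.
\end{proof}

\section{Phase transition}\label{sec:transition}

In this section $h=0$, and $\rho$ stands for $\rho(\beta)$. By \eqref{integral} and Lemma~\ref{monotone}(c) we have $M(\beta)=\E\,m_0(T)$.

\subsection{Taylor coefficients.}
Let $f$ be an entire function with $a_k=f^{(k)}(0)\geq0$ for all $k$ and $a_0>0$. Put $L_0(f)=a_1/a_0$. Let $L(f)$ be the least $L\geq 0$ such that $a_{k+1}\leq La_k$ for all $k$, and let $L(f)=\infty$ if there is no such $L$. The condition says that $f'\leq Lf$ coefficientwise. Hence
$$L(fg)\leq L(f)+L(g),\qquad L_0(fg)=L_0(f)+L_0(g),\qquad L(e^{zs})=L_0(e^{zs})=z.$$
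Moreover, $L$ is lower semicontinuous under locally uniform convergence.

\begin{Lemma}\label{contraction}
Suppose that $L(f)<\infty$. Then
$$L(Kf)\leq\rho L(f)\qquad\text{and}\qquad L_0(Kf)\geq\rho L_0(f)e^{-L(f)^2}.$$
The first inequality is strict if $f''(0)>0$.
\end{Lemma}

\begin{proof}
Write $L=L(f)$, $b_k=(Kf)^{(k)}(0)$, $\psi_i=F^{(i)}(\beta^2)$ and $\gamma_i=2\beta\psi_{i+1}/\psi_i$. Then $\gamma_0=\rho$. From $\varphi_n'(z)=z\varphi_{n+2}(z)/n$ we see that $F^{(i)}$ is a positive multiple of the function \eqref{product} belonging to the dimension $N+2i$. Hence it is strictly log-concave on $[0,\infty)$, which gives $\gamma_0>\gamma_1>\gamma_2>\cdots$.

The image of $s^n/n!$ under $K$ is the coefficient of $\zeta^n$ in \eqref{symbol}. Consequently
$$b_k=(2\beta)^k\sum_{j\geq0}\frac{\psi_{k+j}\,a_{k+2j}}{j!},\qquad\text{and so}\qquad b_{k+1}\leq L\,(2\beta)^k\sum_{j\geq0}\gamma_{k+j}\frac{\psi_{k+j}\,a_{k+2j}}{j!}.$$
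Thus $b_{k+1}\leq\gamma_1Lb_k$ for $k\geq1$, and $b_1\leq\rho Lb_0$. If $a_2>0$, then $L>0$ and the last inequality is strict. This proves the claims about $L(Kf)$.

Finally, $b_1\geq2\beta\psi_1a_1=\rho\psi_0a_1$, while \eqref{product} gives
$$b_0\leq a_0F(\beta^2+L^2)\leq a_0F(\beta^2)F(L^2)\leq a_0\psi_0\cosh(L)\leq a_0\psi_0e^{L^2}.\qedhere$$
\end{proof}

\subsection{The critical point.}
We split Theorem~\ref{phase-transition} into two propositions.

\begin{Prop}\label{subcritical}
If $\kappa\rho\leq1$, then $M(\beta)=0$ and $\Phi(\beta,0)=\frac{\ovd}{2}\ln\varphi(\beta)$.
\end{Prop}

\begin{proof}
First consider the Galton--Watson tree whose root has the same offspring law as the other vertices, and let $p=\lim_Rp_R^\beta$ on this tree. We have $\E L(p_0^\beta)=\beta\kappa$. By \eqref{tree-recursion} and Lemma~\ref{contraction}, $\E L(p_{R+1}^\beta)\leq\kappa\rho\,\E L(p_R^\beta)$. So $\E L(p)\leq\beta\kappa<\infty$ by Fatou's lemma. The recursion of Lemma~\ref{monotone}(b) gives
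$$\E L(p)\leq\kappa\,\E L(Kp)\leq\kappa\rho\,\E L(p).$$
If $\kappa\rho<1$, then $L(p)=0$ almost surely.

If $\kappa\rho=1$, then $L(Kp)=\rho L(p)$ almost surely, so $p''(0)=0$ almost surely by Lemma~\ref{contraction}. Suppose that $p'(0)>0$ with positive probability. Since $\kappa=1/\rho>1$, with positive probability the root has two children whose densities have a positive derivative at $0$. Two factors in the recursion then have positive linear terms, so $p''(0)>0$, a contradiction. Hence $p'(0)=0$ almost surely. Together with $L(p)<\infty$, this again gives $L(p)=0$.

Thus $p\equiv1$ almost surely. On $T$ it follows that $p_{u\to o}\equiv1$ for all $u\sim o$. Since $K1=\varphi(\beta)$, we also get $p_{o\to u}\equiv p_T\equiv1$. Therefore $m_0(T)=0$ and $\Psi(T,o)=\frac12\deg(o)\ln\varphi(\beta)$.
\end{proof}

\begin{Prop}\label{supercritical}
If $\kappa\rho>1$, then $M(\beta)>0$.
\end{Prop}

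\begin{proof}
Choose $\lambda$ with $1/\rho<\lambda<\kappa$. The tree $T$ is infinite with positive probability, and by a theorem of Lyons \cite{Ly} its branching number is then almost surely $\kappa$. This implies that there are a constant $C=C(T)$ and a function $\mu\geq0$ on the vertices such that
$$\mu(o)=1,\qquad\mu(v)=\sum_{u\text{ child of }v}\mu(u),\qquad\mu(v)\leq C\lambda^{-|v|}.$$
It suffices to show that $m_0(T)>0$ for every such tree.

Put the field $\mu(v)\rho^{-R}$ on each vertex $v$ of depth $R$, and no field elsewhere in $T_R$. For large $R$ these fields are at most $\beta c(v)$. So the resulting mean of $s_o$ is at most the mean of $p_R^\beta$. Let $f_v$ be given by \eqref{tree-recursion}. Lemma~\ref{contraction} and induction towards the root give
$$L(f_v)\leq\mu(v)\rho^{-|v|}\leq C(\lambda\rho)^{-|v|},\qquad L_0(f_v)\geq\mu(v)\rho^{-|v|}\exp\Big(-C^2\sum_{k>|v|}(\lambda\rho)^{-2k}\Big).$$
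Hence $L(f_o)\leq1$ and $L_0(f_o)\geq c_0$, where $c_0>0$ does not depend on $R$. All moments of $\nu$ are non-negative, and the second is $1/N$. Therefore
$$\frac{\int sf_o\,d\nu}{\int f_o\,d\nu}\geq\frac{f_o'(0)/N}{e\,f_o(0)}\geq\frac{c_0}{eN}.$$
Letting $R\to\infty$ gives $m_0(T)>0$.
\end{proof}

Propositions~\ref{subcritical} and~\ref{supercritical} are parts (i) and (ii) of Theorem~\ref{phase-transition}. For part (iii), note that $M(\beta)=\inf_R\E\int s\,p_R^\beta\,d\nu$ is an infimum of continuous functions of $\beta$, so it is upper semicontinuous. It is non-negative and vanishes at $\beta_c$, so it is continuous there.

\subsection{Examples.}

\begin{Ex}
For the XY model we have $W(s,t)=e^{\beta st}\cosh\big(\beta\sqrt{(1-s^2)(1-t^2)}\big)$. On $G(n,c/n)$ with $c>1$, the critical point is the solution of $cI_1(\beta)=I_0(\beta)$. This is the value predicted in \cite[equation (34)]{Co}.
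\end{Ex}

\begin{Ex}
For the Heisenberg model, $\nu$ is uniform on $[-1,1]$ and $\rho(\beta)=\coth\beta-1/\beta$. On cubic graphs with girth tending to infinity we have $\kappa=2$, so $\beta_c\approx1.797$. For $\beta\leq\beta_c$ we get
$$\lim_{n\to\infty}Z_{G_n}(\beta,0)^{1/v(G_n)}=\Big(\frac{\sinh\beta}{\beta}\Big)^{3/2}.$$
\end{Ex}

\section{Selected remarks}

\begin{Rem}
For graphs of bounded degree we can say exactly when the Bethe approximation is asymptotically correct. We have $\ln Z_{G_n}=B_{G_n}+o(v(G_n))$ if and only if, for every $g$, the graph $G_n$ has $o(v(G_n))$ cycles of length at most $g$. Necessity is Theorem~\ref{lower-bound}. For sufficiency, every subsequence of such a sequence has a further subsequence that converges to a random tree, and Theorem~\ref{convergence} applies to it.
\end{Rem}

\begin{Rem}
For $h>0$ the function $\Phi(\beta,\cdot)$ is differentiable, by \eqref{integral} and Theorem~\ref{uniqueness}. Since $\ln Z_G$ is convex in $h$, the magnetization of the isotropic model also converges:
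$$\lim_{n\to\infty}\frac{1}{v(G_n)}\sum_v\langle s_v\rangle_{G_n}=\E\,m_h(T).$$
\end{Rem}

\begin{Rem}
Our proof uses that all fields point in the same direction. Some such assumption seems to be necessary: for the XY model with randomly oriented fields, Lupo, Parisi and Ricci-Tersenghi \cite{LPR} found numerical evidence of replica symmetry breaking.
\end{Rem}

\end{document}
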